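\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\TT}{\mathbb{T}}

\begin{document}
\title{Hamilton cycles in cubic expanders of large constant girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Regular graphs with very strong expansion are known to be hamiltonian, but
expansion of that strength requires large valency. For cubic graphs, neither
expansion nor large girth alone guarantees a Hamilton cycle. We prove that
together they do. For every $\varepsilon>0$ there is a constant $g$ such that
a connected cubic graph is hamiltonian whenever its girth is at least $g$ and
its nontrivial eigenvalues have absolute value at most $3-\varepsilon$. The
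bound on the girth does not depend on the order of the graph. In particular,
all cubic Ramanujan graphs whose girth exceeds an absolute constant are
hamiltonian, and so are the cubic graphs of all congruence subgroups of the
modular group that lie in a principal congruence subgroup of sufficiently
large level.
\end{abstract}

\section{Introduction}

The question of Lov\'asz whether every connected vertex-transitive graph has
a Hamilton path, and its companion about Hamilton cycles in Cayley graphs, are
open even for cubic graphs. In general, only a cycle of linear length is
guaranteed (Ma and Zhao \cite{MZ}). One of the few tools for the cubic case
comes from decycling. Payan and Sakarovitch \cite{PS} described minimum
decycling sets of cyclically $4$-edge-connected cubic graphs, and Nedela,
Seifrtov\'a and \v{S}koviera \cite{NSS} showed that the complement of such a
set can be taken to induce a tree. In a suitable map this tree becomes a tree
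of hexagonal faces with a very long boundary. The method originates in the
following result on quotients of the modular group.

\begin{theorem}{\rm (Glover and Maru\v{s}i\v{c} \cite{GM})}
A cubic Cayley graph generated by an involution $a$ and an element $b$ such
that $ab$ has order $3$ contains a Hamilton path. If its order is $2\pmod4$,
it contains a Hamilton cycle.
\end{theorem}

This approach needs hexagons, so it says nothing about graphs without short
cycles. For those it is natural to look to expansion. Almost all cubic graphs
are hamiltonian (Robinson and Wormald \cite{RW}), and one would like a
deterministic property of random graphs that accounts for this. For a
connected $d$-regular graph $G$ let $\lambda(G)$ be the largest absolute value
of an adjacency eigenvalue different from $\pm d$. A conjecture of Krivelevich
and Sudakov was settled as follows.

\begin{theorem}{\rm (Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and
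Sudakov \cite{DM})}
There is a constant $C$ such that every connected non-bipartite $d$-regular
graph with $\lambda(G)\le d/C$ is hamiltonian.
\end{theorem}

The hypothesis forces $d$ to be large. Brada\v{c} and Janzer \cite{BJ} allow a
much smaller spectral gap, at the price of polylogarithmic valency. Particular
hamiltonian cubic expanders were constructed by Pak and Radoi\v{c}i\'c
\cite{PR}. However, there are non-hamiltonian cubic expanders (see \cite{LT}),
and there are non-hamiltonian cubic graphs of arbitrarily large girth, for
example the snarks of Kochol \cite{Ko}. Our main result shows that these two
phenomena cannot be combined.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a constant $g$ such that every connected
cubic graph $G$ with $\lambda(G)\le3-\varepsilon$ and girth at least $g$ has a
Hamilton cycle.
\end{theorem}

Since $g$ is independent of the order, every edge of $G$ may lie on many
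cycles of bounded length. Bipartite graphs are included. We record two
consequences.

\begin{corollary}\label{vt}
{\rm (i)} Every cubic Ramanujan graph whose girth exceeds a certain absolute
constant is hamiltonian.

{\rm (ii)} For every $h>0$, all cubic vertex-transitive graphs with edge
expansion at least $h$ and sufficiently large girth are hamiltonian.
\end{corollary}

The modular group $\Gamma=\PSL(2,\mathbb Z)=\langle a,b\mid a^2=b^3=1\rangle$
acts on the infinite cubic tree $\TT$. Let $\Gamma(N)$ be its principal
congruence subgroup of level $N$.

\begin{corollary}\label{mod}
If $N$ is sufficiently large, then the cubic graph $\Delta\backslash\TT$ is
hamiltonian for every congruence subgroup $\Delta\le\Gamma(N)$. If $\Delta$ is
normal in $\Gamma$, the Cayley graph of $\Gamma/\Delta$ with generators $a$
and $b$ is hamiltonian as well.
\end{corollary}

The proof of Theorem~\ref{main} has two parts. First we delete a matching that
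covers most vertices and meets all short cycles, while leaving a sparse
expander on which the matching can be completed in many ways. Then we study a
random completion and join the cycles of the complementary $2$-factor by
switches placed in advance.

Several ingredients have predecessors. The local lemma was used to find
expanding subgraphs of expanders by Frieze and Molloy \cite{FM} and, with
large girth, by Benjamini, Fraczyk and Kun \cite{BFK}. Granet and Joos
\cite{GJ} analysed random perfect matchings of dense graphs by switching along
alternating random walks. Paths obtained from conditioned random walks appear
in \cite{BJ}. Our switch is a variant of the absorbers and comparators used in
\cite{BJ,DM}.

Section~\ref{prel} fixes the terminology and Section~\ref{red} contains the
first part of the proof. The second part occupies
Sections~\ref{walks}--\ref{free}. The main results are deduced in
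Section~\ref{appl}, and some open questions follow.

\section{Preliminaries}\label{prel}

The order of $G$ is denoted by $n$, and logarithms are binary. A \emph{dart}
is an oriented edge. A walk is \emph{reduced} if no dart is immediately
followed by its reverse. A ball of radius $t$ in a cubic graph has fewer than
$3\cdot2^t$ vertices, and it induces a tree if $2t+1$ is less than the girth.

A graph is an \emph{$h$-expander} if every set $X$ of at most half of its
vertices is left by at least $h|X|$ edges. It is a \emph{two-sided
$h$-expander} if it is a bipartite $h$-expander or its bipartite double cover
is an $h$-expander. We write $G\times K_2$ for the double cover and speak of
its levels $0$ and $1$. A \emph{fractional perfect matching} is a nonnegative
function $x$ on the edges whose sum at every vertex is $1$.

Besides Cheeger's inequality \cite{HLW} and Chernoff's bounds, we use the
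following standard facts.
\begin{itemize}
\item A fractional perfect matching that gives weight at least $1$ to the cut
around every odd set is a convex combination of perfect matchings (Edmonds,
see \cite{Sch}).
\item A network has a flow with net outflows $b(v)$, where $\sum b(v)=0$, if
the capacity leaving each set $Y$ is at least $b(Y)$ (Gale, see \cite{Sch}).
\item A graph with $p$ vertices and at least $(1+a)p$ edges, $0<a<1$, has a
cycle of length $O(a^{-1}\log p)$.
\item A sum of independent nonnegative variables $\xi_i$ falls $t$ below its
mean with probability at most $\exp(-t^2/(2\sum\mathbb E\xi_i^2))$.
\end{itemize}
We need the local lemma in its conditional form, see \cite{AS,HSS}.

\begin{lemma}\label{lll}
Consider finitely many bad events $A$, each with a set of neighbours and a
number $z_A\in[0,1/2]$. Suppose that, conditioned on the failure of any set of
non-neighbours, $A$ has probability at most $z_A\exp(-2\sum_{B\sim A}z_B)$.
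Then the event $\mathcal G$ that no bad event occurs has positive probability.
Moreover, for every event $E$ and every family $\mathcal N$ of bad events,
\begin{equation}\label{hss}
\Pr(E\mid\mathcal G)\le
\Pr(E\mid\text{no bad event outside }\mathcal N)\,
\exp\Big(2\sum_{A\in\mathcal N}z_A\Big).
\end{equation}
\end{lemma}

In particular, suppose that some objects are chosen independently and each bad
event involves one or two of them. If the bad events involving any one object
have total probability at most $1/20$, then all can be avoided.

\begin{lemma}\label{count}
For every $\varepsilon>0$ there are $\eta>0$ and $t_0$ with the following
property. In a connected cubic graph with $\lambda(G)\le3-\varepsilon$, any
two vertices are joined by at most $2^{(1-20\eta)t}$ reduced walks of length
$t$, provided that $t_0\le t\le\log n$.
\end{lemma}

\begin{proof}
The matrices counting reduced walks are polynomials in the adjacency matrix
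$A$, with $A_{t+1}=AA_t-2A_{t-1}$ for $t\ge2$. The eigenvalues $\pm3$
contribute at most $3\cdot2^t/n\le3$ to an entry. For
$|\lambda|\le3-\varepsilon$ the roots of $z^2-\lambda z+2$ have modulus at
most some $\mu<2$, so the other eigenvalues contribute $O(t\mu^t)$.
\end{proof}

The two parts of the proof meet in the following notion. A \emph{$c$-template}
is a cubic graph of girth at least $c\log n$ together with a fractional perfect
matching $x$ whose values lie in $\{0\}\cup[c,1-c]$ and whose support is a
two-sided $c$-expander. Edges with $x(e)=0$ are \emph{forced}.

\section{From expanders to templates}\label{red}

This section removes the short cycles.

\begin{theorem}\label{reduction}
For every $\varepsilon>0$ there are $c>0$ and $g$ with the following property.
Every connected cubic graph $G$ with $\lambda(G)\le3-\varepsilon$ and girth at
least $g$ has a spanning subgraph obtained from a $c$-template of order at
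least $cn$ by subdividing forced edges.
\end{theorem}

Take $\eta$ from Lemma~\ref{count}. We choose $\rho,\gamma,\delta$ sufficiently
small and then $\ell,r_2,g$ sufficiently large, in this order, with $1/\gamma$
an integer. Put
\begin{gather*}
r=\lceil30\varepsilon^{-1}\log(1/\rho)\rceil,\qquad d=r^2,\qquad
L=\lceil20r/\eta\rceil,\\
r_1=\gamma^{-2}+8r,\qquad s=2(r_1+\ell)+2.
\end{gather*}
Note that $n\ge2^{g/2}$ is large. A \emph{class} means a colour class if $G$
is bipartite, and $V(G)$ otherwise.

\medskip\noindent\textbf{Construction.}
Choose a matching $M$ of $G$ with probability proportional to $\omega^{|M|}$,
where $\omega=(1-\delta)/(2\delta^2)$. This is the monomer--dimer model of
\cite{HL}. Let $U$ be the set of unmatched vertices, let
$\varphi(v)=\max\{0,1-\gamma^2\operatorname{dist}(v,U)\}$, and set
\[
x_0(uv)=\big(1-\max\{\varphi(u),\varphi(v)\}\big)1_M(uv)
+\tfrac13\min\{\varphi(u),\varphi(v)\}.
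\]
The sum of $x_0$ at each vertex lies in $[1-2\gamma^2,1]$. Obtain $\bar x$ from
$x_0$ by replacing the values below $\gamma$ with zero. Its vertex sums lie in
$[1-4\gamma,1]$. Regard $\bar x$ as a symmetric matrix and put
$Q=\frac13A\bar x$. The diagonal of $Q$ is positive.

A \emph{pair} is an ordered pair $(u,v)$ with $u\ne v$ and $Q^r(u,v)>0$. Its
\emph{path} is the shortest $u$--$v$ path. This path has even length at most
$2r$, and $\bar x$ is positive on its even-numbered edges. Independently
\emph{mark} each vertex with probability $\rho$, and \emph{select} each pair
$(u,v)$ if an independent uniform variable from $[0,1]$ attached to it is less
than $(d/\rho)Q^r(u,v)$.

A vertex $v$ is \emph{exceptional} if it lies within distance $\gamma^{-2}+3r$
of $U$. Any other vertex $v$ is exceptional if one of the following conditions
fails.
\begin{itemize}
\item[(E1)] Each edge at $v$ outside $M$ lies on the path of a selected pair
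$(v,u)$ with $u$ marked.
\item[(E2)] Each edge outside $M$ at the mate of $v$ lies on the path of a
selected pair $(u,v)$ with $u$ marked.
\item[(E3)] At most $4d$ selected pairs consist of $v$ and a marked vertex.
\end{itemize}
A \emph{hub} is a vertex that is marked or lies within distance $2r$ of an
exceptional vertex. A \emph{link} is a pair of hubs that is selected or has an
exceptional end. Let $G^*$ consist of the edges with $x_0<1$ and the paths of
all links.

\medskip
The links will carry a small flow that corrects $x_0$. Let $\Pi$ be the
orthogonal projection onto the functions constant on each class. The matrix
$\bar x$ is within $O(\gamma)$, in norm, of a contraction that commutes with
$\Pi$ and agrees with $A/3$ on its range. Hence
\begin{equation}\label{norm}
\|Q^r-\Pi\|\le(1-\varepsilon/3)^r+O(r\gamma)\le\rho^{10}.
\end{equation}
In particular, $(d/\rho)Q^r(u,v)\le1$.

Whether an edge belongs to $G^*$ depends only on the random choices within
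distance $r_1$. The construction can therefore be run on $\TT$, where we use
the following automorphism-invariant law for $M$. An edge is present with
probability $(1-\delta)/(3-\delta)\ge1/4$. Given its state, its two sides are
independent. If the edge leading to $v$ is absent, then $v$ is unmatched with
probability $\delta$, and is otherwise matched along either remaining edge
with equal probability.

\begin{lemma}\label{tree}
On $\TT$, a given path $P$ of sufficiently large length $t$ lies in $G^*$ with
probability at most $2^{-(1-5\eta)t}$.
\end{lemma}

\begin{proof}
First consider a path $B$ of length $L$. Let $E_B$ be the event that all
vertices within distance $8r$ of $B$ are matched and that $B\subseteq G^*$ when
the construction is run as if $U$ were empty. This event depends only on the
choices within distance $8r$ of $B$.

\medskip\noindent Claim. \emph{$\Pr(E_B)\le2^{-(1-\eta/2)L}$.}

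\medskip\noindent Proof of Claim.
Fix $M$. Each count in (E1) and (E2) is a sum of independent indicators with
mean at least $d/3$, and the count in (E3) has mean at most $2d$. Since
$d=r^2$, an exceptional vertex occurs within distance $4r$ of $B$ with
probability at most $2^{-2L}$. If there is none, all links whose paths meet $B$
are selected pairs of marked vertices.

The expected number of selected pairs of marked vertices whose paths meet $B$
is at most $\rho d(L+1)(2r+1)\le\rho^{1/2}$, because $A/3$ and $\bar x$ have
row and column sums at most $1$. Disjoint pairs behave independently. Thus
there is a constant $J$, depending only on $\varepsilon$, such that $J$
disjoint pairs of this kind occur with probability at most
$\rho^{J/2}\le2^{-2L}$.

Call $B$ \emph{regular} if $E_B$ holds and neither of these two rare events
occurs. Then all links meeting $B$ have an end in a set of at most $2J$ hubs,
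so by (E3) there are at most $8Jd$ of them. The paths belonging to one hub all
pass through the vertex of $B$ nearest to that hub, so two of them cover all
their intersections with $B$. Consequently $B$ is a concatenation of at most
$8J+1$ paths, each contained in $\TT-M$ or in the path of a link. At most
$((L+1)(16Jd+2))^{8J+1}=r^{O(1)}$ regular paths can therefore start at one
vertex. By symmetry, $B$ is regular with probability at most $r^{O(1)}2^{-L}$.
The claim follows for small $\rho$.

\medskip
Divide $P$ into blocks of length $L$ separated by gaps of length $20r$. There
are at least $(1-2\eta)t/L$ blocks. Suppose that more than $\eta t/L$ of them
lie within distance $r_1$ of $U$. Then at least $\eta t/(3r_1)$ of the at most
$t2^{r_1+2}$ vertices within distance $r_1$ of $P$ are unmatched. When $M$ is
exposed outwards from a root, each vertex is unmatched with conditional
probability at most $\delta$. So this case has probability at most $2^{-t}$,
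for small $\delta$.

Otherwise $P\subseteq G^*$ implies $E_B$ for at least $(1-3\eta)t/L$ blocks,
which can be chosen in at most $2^{t/L}$ ways. Conditioning on earlier blocks
increases $\Pr(E_B)$ at most fourfold, as we see by conditioning on the state
of the middle edge of the preceding gap. By the claim, this case has
probability at most $2^{-(1-4\eta)t}$.
\end{proof}

\begin{lemma}\label{outcome}
Some outcome of the construction in $G$ has the following properties.
\begin{itemize}
\item[{\rm(i)}] The girth of $G^*$ exceeds $\log n$.
\item[{\rm(ii)}] Every path of length $r_2$ in $G-M$ meets $U$.
\item[{\rm(iii)}] For every partition $\{Y,Y'\}$ of the hubs of a class, at
least $\frac1{10}\min\{|Y|,|Y'|\}$ links lead from $Y$ to $Y'$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a path \emph{separated} if vertices more than $s$ apart along it are more
than $s$ apart in $G$. The $(r_1+\ell)$-neighbourhood of a separated path $P$
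of length $t$ is a tree, the same as in $\TT$.

Condition on the states of all edges not contained in this tree. Each branch
hanging off the $r_1$-neighbourhood of $P$ influences the rest only through the
probability $p$ that its root is unmatched in the model on that branch. These
probabilities obey $p=1/(1+\omega(p'+p''))$, where $p'$ and $p''$ belong to the
two subbranches. The iterates of $p\mapsto1/(1+2\omega p)$ converge to $\delta$
from both $0$ and $1$. By monotonicity, every $p$ is arbitrarily close to
$\delta$ when $\ell$ is large. Hence any event determined within distance $r_1$
of $P$ has conditional probability at most $e^{\delta t/4}$ times its
probability on $\TT$.

We define two kinds of bad events.
\begin{itemize}
\item A separated path of length $t$, where $g/2\le t\le\log n$, with ends at
distance at most $s+1$, lies in $G^*$. Put
$z=e^{\delta t/2}2^{-(1-5\eta)t}$.
\item A path of length $t=r_2$ avoids $M$ and $U$. Put
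$z=e^{\delta t/2}((1-\delta)/2)^{t-1}$.
\end{itemize}
Two events are neighbours if their paths are within distance $s$. Let $\sigma$
be the largest sum of the numbers $z$ over the paths through one vertex. At
most $(t+1)2^{s+5}2^{(1-10\eta)t}$ paths of the first kind and of length $t$
contain a given vertex: choose the shorter side, then the other end, and apply
Lemma~\ref{count} to the longer side. At most $3(t+1)2^t$ paths of the second
kind contain it. Thus $\sigma$ is arbitrarily small for large $r_2$ and $g$,
and Lemma~\ref{lll} applies.

The event $\mathcal G$ implies (ii). It also implies (i). Indeed, in a cycle of
length at most $\log n$ take a shortest subpath of length greater than $s$
whose ends are within distance $s$, and delete its last vertex. The result is a
path of the first kind.

Fix a class, of size $n_0$. By Chernoff's bound and \eqref{hss}, it has at
least $\rho n_0/2$ marked vertices with probability $1-o(1)$ given
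$\mathcal G$. For (iii) it suffices to show that a set $Y$ of its hubs that
misses at least $\rho n_0/4$ of its marked vertices is left by $|Y|/10$ links
and entered by $|Y|/10$ links. We may assume that $Y$ is connected when
vertices at distance at most $2r$ are regarded as adjacent, since no link joins
different components.

\medskip\noindent Case 1. \emph{$|Y|\ge\log n$.}
Fix an arbitrary connected set $Y$ of this size in the class, and put
$w(v)=\sum_{u\in Y}Q^r(u,v)$. We want the marked vertices outside $Y$ to have
total weight at least $\rho|Y|/5$. If $|Y|\ge\rho^2n_0$, this follows from
\eqref{norm} whenever there are $\rho n_0/4$ of them. If $|Y|<\rho^2n_0$, then
\eqref{norm} gives $\sum w(v)^2\le4\rho^2|Y|$. The weight outside $Y$ is then
at least $|Y|/2$, and the desired bound fails with probability at most
$\exp(-|Y|/(200\rho))$.

Given this weight, fewer than $|Y|$ selected pairs lead from $Y$ to marked
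vertices outside $Y$ with probability at most $\exp(-d|Y|/40)$. Entering pairs
are treated in the same way. These estimates hold conditionally on $M$ and on
all choices farther than $2r$ from $Y$. By \eqref{hss}, conditioning on
$\mathcal G$ multiplies them by at most $2^{|Y|}$. There are at most
$n2^{O(ry)}$ connected sets of size $y$. So, with conditional probability
$1-o(1)$, all sets in this case have the required links.

\medskip\noindent Case 2. \emph{$|Y|<\log n$.}
Suppose that fewer than $|Y|/10$ links leave $Y$. Let $Y_1$ consist of the hubs
of $Y$ at which none of them starts. For an exceptional $u\in Y_1$ take all
links $(u,v)$ with $Q(u,v)>0$. For any other $u\in Y_1$ take two links provided
by (E1). Let $Z\subseteq G\times K_2$ consist of the copy of $Y$ on level $0$
and the lifts of the paths of these links that start there. Then
$|V(Z)|=O(r|Y|)$.

Let each edge $e$ of $Z$ give $1-\bar x(e)$ to its end on level $0$ and
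$\bar x(e)$ to its end on level $1$. Each vertex of $Y_1$ receives at least
$2-O(\gamma)$, because an edge at it can be missing from $Z$ only if
$\bar x\ge1-4\gamma$ there. Each vertex of $Z$ outside $Y$ receives at least
$1-O(\gamma)$. Thus
\[
|E(Z)|\ge(1-O(\gamma))|V(Z)|+|Y_1|-|Y-Y_1|\ge(1+\Omega(1/r))|V(Z)|.
\]
So $Z$, and hence $G^*$, has a cycle of length $O(r\log\log n)$, contrary to
(i).

For entering links use (E2), or all links $(u,v)$ with $Q(u,v)>0$ at an
exceptional $v$, and interchange the two shares. Now each vertex outside
$Y-Y_1$ receives at least $1-O(\gamma)$. Each $v\in Y_1$ has a neighbour on
level $1$ that keeps all three edges in $Z$ and so receives at least $2$. There
are at least $|Y_1|/3$ such neighbours, which gives the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Take the outcome from Lemma~\ref{outcome}. At each vertex where the sum of
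$x_0$ is less than $1$, add half of the deficit to an incident edge with
$\bar x>0$. Afterwards the deviations of the vertex sums from $1$ are
$O(\gamma^2)$, vanish outside the hubs, and add up to zero on each class.

Sending $f$ along a link $(u,v)$ means alternately adding and subtracting $f$
on its path. This changes only the sums at $u$ and $v$, by $f$ and $-f$. Send
$\gamma^2$ along every link. By (iii) and Gale's theorem, a further
nonnegative flow of $O_r(\gamma^2)$ on each link makes all sums equal to $1$.
Each edge has changed by $O_r(\gamma^2)$, and subtraction occurred only where
$x_0\ge\gamma$. We have obtained a fractional perfect matching $x$ with nonzero
values at least $\gamma^2/3$. It is positive on the paths of all links and on
the support of $x_0$, and it equals $1$ outside $G^*$.

Let $H$ be the graph formed by the edges with $0<x<1$. Its vertices are the
hubs and the vertices on the paths of links. Let $\tilde H=H$ if $G$ is
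bipartite, and $\tilde H=H\times K_2$ otherwise. The hubs of $\tilde H$ form
two families, according to class or level. By (ii), $|U|=\Omega(n)$, and the
edges at $U$ give $\Omega(n)$ edges between the two families.

Consider a cut of $\tilde H$ with $j$ edges. Only $O(j)$ paths of links cross
it. By (iii), each family lies on one side apart from $O(j)$ hubs. If these two
sides differ, then $j=\Omega(n)$. Every vertex is within distance $2r$ of a
hub, so in either case one side has $O(j)$ vertices. Hence $H$ is a two-sided
expander, with a constant depending only on $\varepsilon$.

Delete the edges with $x=1$ from $G$. By (i), the remaining graph has girth
greater than $\log n$. By (ii), each of its paths of length $r_2$ meets $H$.
Suppressing the $2$-valent vertices yields the required template.
\end{proof}

\section{Random walks and random matchings in templates}\label{walks}

This section and the next two are devoted to the following theorem.

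\begin{theorem}\label{template}
For every $c>0$, every sufficiently large $c$-template has a Hamilton cycle
containing all forced edges.
\end{theorem}

From now on $G$ is a $c$-template with support $H$, and all notation of
Section~\ref{red} is released. Implicit constants depend on $c$. A quantity is
\emph{negligible} if it is $n^{-\Omega(1)}$.

The forced edges form a matching. By expansion, a path of $2$-valent vertices
of $H$ has bounded length. Moreover, $x$ satisfies Edmonds' condition. Cuts
with two large sides are covered by expansion, and a small odd set induces a
forest, whose colour classes differ in size. Hence $H$ has a perfect matching.
For a perfect matching $M$ of $H$ we write $F=G-M$. Our random $M$ has law
\[
\mu(M)\ \propto\ \prod_{e\in M}x(e)(1-x(e)).
\]

We use two Markov chains on darts.
\begin{itemize}
\item The \emph{route walk} moves from $(u,v)$ to $(v,w)$, $w\ne u$, with
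probability $x(e)/(1-x(uv))$, where $e$ is the third edge at $v$.
\item The \emph{$M$-walk} moves from a dart $(u,v)$ of $M$ to a dart $(w,w')$
of $M$, where $w\ne u$ is adjacent to $v$, with probability
$x(vw)/(1-x(uv))$. If $H$ is bipartite, we restrict it to the darts starting
in one colour class.
\end{itemize}
Both chains trace reduced walks $X_0,X_1,\ldots$ in $G$, and indices will count
edges of $G$. In both, $\pi(u,v)=1-x(uv)$ is a stationary measure, and time
reversal with respect to $\pi$ amounts to reversing all darts.

\begin{lemma}\label{mix}
There are $\beta=\Omega(1)$ and $T=O(\log n)$ such that both chains have the
following properties, uniformly in $M$.
\begin{itemize}
\item[{\rm(i)}] Given the past, any prescribed continuation of $s$ edges has
probability $O(2^{-\beta s})$.
\item[{\rm(ii)}] If steps are taken at the times of a Poisson process of rate
$1$, then $P_t(a,b)=(1+O(n^{-2}))\pi(b)/\sum\pi$ for all states $a,b$ and all
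$t\ge T$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Of any two consecutive steps of the route walk, one is a choice between
two options, each of probability at most $1-c$. For the $M$-walk, every
$3$-valent vertex of $H$ inside a path is the site of such a choice in one of
the two directions. The probabilities of the two directions agree up to a
constant factor, so both are exponentially small.

(ii) It suffices to show that the undirected graph of possible transitions is
an expander. Cheeger's inequality then gives
$\langle f,(I-P)f\rangle_\pi=\Omega(\|f\|_\pi^2)$ for $f$ of mean zero, so
$\|P_tf\|_\pi$ decays exponentially.

For the $M$-walk, this graph arises from $H\times K_2$, or from a bipartite
$H$, by contracting a perfect matching. For the route walk, the six darts at a
$3$-valent vertex of $H$ form a hexagon of transitions. At a $2$-valent vertex
they form two connected triples, each containing a dart of both edges of $H$.
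Following $H$ to a $3$-valent vertex, we see that any two darts at a vertex are
at bounded distance in the transition graph. Hence a cut with $j$ transitions
splits the darts at only $O(j)$ vertices, and expansion is inherited from $G$.
\end{proof}

Decrease $\beta$ so that $\beta\le1$ and $(1-c/2)^{1/3}\le2^{-\beta}$. Choose a
multiple $R$ of $20$, with $R=\Theta(\log n)$, so small that the girth exceeds
$10R_2$, where
\[
R_1=\lceil7R/\beta\rceil,\qquad R_2=\lceil30R_1/\beta\rceil.
\]
A path of length $s\le R_2$ is determined by its ends. For such $s$ and every
vertex set $W$ we therefore have
\begin{equation}\label{hit}
\Pr(X_i\in W\mid X_0,\ldots,X_{i-s})=O(|W|2^{-\beta s}).
\end{equation}

The \emph{bridge} from $a$ to $b$ is the chain of Lemma~\ref{mix}(ii), started
at $a$ and conditioned to be at $b$ at time $3T$. Its \emph{free walks} $X$ and
$Y$ are independent runs of $10T$ steps, started at $a$ and at the reverse of
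$b$. A bridge has more than $10T$ steps with negligible probability. We always
count this as a failure and disregard such outcomes in other events.

Delete one of the time intervals $(0,T)$, $(T,2T)$, $(2T,3T)$ from the bridge.
By Lemma~\ref{mix}(ii), the joint law of the two remaining pieces has density
$1+O(n^{-2})$ with respect to independent runs from the two ends. This gives
two comparison rules.
\begin{itemize}
\item[(B1)] The bridge is the union of its parts up to time $2T$ and from time
$T$. Up to a factor $1+O(n^{-2})$, they are distributed as initial parts of $X$
and $Y$, respectively.
\item[(B2)] Any two vertices of the bridge survive one of the three deletions.
So the existence of a bad pair of vertices is at most about three times as
likely on the bridge as on $X\cup Y$.
\end{itemize}

For an edge $uv$ of $H-M$, the \emph{random circuit through $uv$} consists of
$uv$ and the bridge of the $M$-walk from the dart of $M$ leaving $u$ to the
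dart of $M$ entering $v$. A subgraph is \emph{$t$-convex} if it contains every
path of length at most $t$ between two of its vertices.

\begin{lemma}\label{circuit}
With negligible probability of failure, the random circuit is a $3R_1$-convex
alternating cycle.
\end{lemma}

\begin{proof}
By (B2) and \eqref{hit} with $s=R_2$, the probability that two positions at
cyclic distance greater than $2R_2+1$ are within distance $3R_1$ in $G$ is
$O(T^22^{3R_1-\beta R_2})$. Arcs of length at most $2R_2+1$ are the unique
shortest paths between their ends.
\end{proof}

A vertex set $S$ is \emph{$\kappa$-sparse} if its intersection with every ball
of radius $R$ induces at most $\kappa$ components. An \emph{approach} from
$v\notin S$ is a path of length at most $R$ that starts at $v$ and has
precisely its last vertex in $S$. Since balls are trees, there are at most
$\kappa$ approaches from $v$. A dart is \emph{$t$-clear} of $S$ if no reduced
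walk of length at most $t$ starting with it meets $S$ after its first vertex.

A \emph{frame} $(S,N)$ consists of a vertex set $S$ and a matching $N$ that
covers $S$, has all its edges incident with $S$, and extends to a perfect
matching of $H$. An \emph{exit} is a dart $(u,v)$ with $u\in S$, $v\notin S$
and $uv\notin N$. In the next three lemmas $M$ has law $\mu$ conditioned on
$N\subseteq M$.

\begin{lemma}\label{switch}
Let $S$ be $O(\log n)$-sparse, let $(u,v)$ be an exit with $v\notin V(N)$, and
let the other edges $vy$ and $vz$ at $v$ belong to $H$. For $M\supseteq N$
consider the free walks of the random circuit through the one of them that lies
in $F$. Prefix that edge to one walk, so that both start at $v$. Suppose that
for every $M$ their probabilities of reaching $V(N)$ in fewer than $R/10$ edges
add up to at most $q$. Then, for a negligible $\nu$,
\[
\Pr(vy\in F)\ge(1-q-\nu)\frac{x(vz)}{x(vy)+x(vz)}.
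\]
\end{lemma}

\begin{proof}
If a free walk first reaches $V(N)$ at an index at least $R/10$, its preceding
$R/10-1$ edges begin an approach. By Lemma~\ref{mix}(i), this has negligible
probability. By (B1) and Lemma~\ref{circuit}, the random circuit is a cycle
avoiding $V(N)$ with probability at least $1-q-\nu'$, where $\nu'$ is
negligible.

Consider the alternating cycles $C\subseteq H-V(N)$ through $v$ that have
$j+1\le10T+1$ edges in $M$. Let $Z_M=\sum\pi$ be the total stationary mass of
the $M$-walk, and define
\[
w_M(C)=Z_M\,e^{-3T}\frac{(3T)^j}{j!}\,
\frac{\prod_{e\in C-M}x(e)}{\prod_{e\in C\cap M}(1-x(e))}.
\]
If $vy\in F$, then Lemma~\ref{mix}(ii) shows that $\sum_Cw_M(C)$ lies between
$(1-q-\nu')x(vy)$ and $x(vy)$, up to factors $1+O(n^{-2})$. The same holds with
$z$ in place of $y$.

Exchanging the edges along $C$ gives a matching $M'\supseteq N$. It defines a
bijection between the pairs $(M,C)$ with $vy\in F$ and those with $vz\in F$.
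The choice of $\mu$ gives $\mu(M)w_M(C)/Z_M=\mu(M')w_{M'}(C)/Z_{M'}$, and
$Z_{M'}=(1+O(T/n))Z_M$. Summing, we obtain
\[
\Pr(vy\in F)\,x(vy)\ge(1-q-\nu)\Pr(vz\in F)\,x(vz).
\]
Exactly one of the two events occurs, and the lemma follows.
\end{proof}

\begin{lemma}\label{upper}
Let $S$ be $\kappa$-sparse with $\kappa=O(1)$, let $(u,v_1)$ be an exit, and
let $v_1\ldots v_s$ be a path outside $S$ with $R/2\le s\le R_2$. Then $F$
contains this path with probability at most $2^{-\beta s}$.
\end{lemma}

\begin{proof}
Let $t$ be a large constant. Cut the path into at most $4s/R$ pieces of at most
$R/2$ vertices. The $t$-neighbourhood of a piece lies in a ball of radius $R$.
Each component of $S$ in this ball is within distance $t$ of at most $2t+1$
vertices of the piece. Hence all but $O(1)$ vertices $v_i$ are farther than $t$
from $S$.

Reveal the edges of $M$ at $v_1,v_2,\ldots$ in turn, enlarging the frame. At
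such a distant vertex, a free walk that reaches $V(N)$ early follows an
approach for at least $t-1$ edges. So we may take
$q=O(\kappa2^{-\beta t})\le1/4$. If neither forward edge is forced, then by
Lemma~\ref{switch} the factor $F$ leaves the path with probability at least
$c/2$. This applies at $s/3$ vertices at least, since $F$ contains every forced
edge.
\end{proof}

A \emph{route} is a path $P=v_0v_1\ldots v_{l+1}$ such that $(v_0,v_1)$ and
$(v_{l+1},v_l)$ are exits, the inner vertices lie outside $S$, and the route
walk follows $P$ from its first dart with probability $p(P)>0$. Its \emph{side
darts} are the darts leaving $P$ at inner vertices. It is \emph{isolated} if
$l\le10T$ and all side darts are $R/10$-clear of $S\cup V(P)$.

\begin{lemma}\label{lower}
If $S$ is $O(1)$-sparse and $P$ is an isolated route, then
$\Pr(P\subseteq F)=\Omega(p(P))$.
\end{lemma}

\begin{proof}
Reveal the edges of $M$ at $v_1,\ldots,v_l$ in turn. The enlarged frames are
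$O(\log n)$-sparse. A forced edge is followed with certainty, and so is the
last edge.

At any other step $i<l$, isolation implies that $v_i$ is uncovered and that a
free walk can reach a covered vertex early only by following $P$ to $v_{l+1}$.
Only one of the two walks can do so, with probability $O(2^{-\beta(l-i)})$.
This probability is also at most $1-c$, because at $v_l$ the walk must prefer
the last edge of $P$ to the side edge, which lies in $H$. The resulting factors
$1-q-\nu$ in Lemma~\ref{switch} have product $\Omega(1)$. The other factors are
the transition probabilities of the route walk.
\end{proof}

\section{A chain of switches}\label{chain}

We now build the device that joins cycles. A \emph{chain} consists of disjoint
even cycles $C_1,\ldots,C_p$ of $H$ and of connecting paths, disjoint from each
other and internally disjoint from the cycles. If the vertices of $C_j$ are
$a_i$, $i\in\mathbb Z_{2h}$, in cyclic order, then $a_i$ is connected to
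$a_{-i}$ for $2\le i\le h-1$. For $j<p$, the vertex $a_h$ is connected to the
vertex $a_0$ of $C_{j+1}$. The dart leaving $C_j$ at $a_1$ is its \emph{port}.

\begin{lemma}\label{merge}
Let $M$ be a perfect matching of $H$ such that the cycles of a chain are
alternating and its connecting paths lie in $F$. If every cycle of $F$ meets
the chain, then $G$ has a Hamilton cycle containing all forced edges.
\end{lemma}

\begin{proof}
Within $C_j$ and the paths joining its vertices, $F$ forms two strands. If
$a_0a_1\in F$, they are the edge $a_0a_1$ and a path from $a_{-1}$ through
$a_{-2},a_2,a_3,a_{-3},\ldots$ to $a_h$. After exchanging the edges along
$C_j$, they are the edge $a_0a_{-1}$ and a path from $a_1$ to $a_h$. So if the
strands lie on different cycles, the exchange merges these cycles and affects
no others.

Do this for $j=1,\ldots,p$ whenever it applies. Consecutive cycles of the chain
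are connected by paths of $F$, so in the end the whole chain lies on one cycle,
which is spanning. The matching stays in $H$ throughout.
\end{proof}

\begin{lemma}\label{embed}
There are a $2R$-convex chain with $p=\lfloor n2^{-4R}\rfloor$ cycles and a
frame $(S_0,N_0)$ on its vertex set such that, for every perfect matching
$M\supseteq N_0$ of $H$, its cycles are alternating and its connecting paths
lie in $F$.
\end{lemma}

\begin{proof}
Fix a perfect matching $M$ of $H$. Independently sample $2p$ random circuits
through uniformly chosen edges of $H-M$, discarding those that fail in
Lemma~\ref{circuit}. For two circuits $C$ and $C'$ and darts leaving them,
consider the probability that independent route walks of $10T$ steps from these
darts come within distance $2R$ of each other. Let $\theta(C,C')$ be the sum of
these probabilities over all choices of the two darts.

By stationarity and (B1), a sampled circuit contains a given vertex with
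probability $O(T/n)$. Also, the probabilities that route walks from all darts
of $G$ visit a given vertex add up to $O(T)$. Hence
$\mathbb E\,\theta(C,C')=O(T^42^{2R}/n)$. By Markov's inequality we can retain
$p$ cycles such that
\begin{equation}\label{theta}
\sum_{C'\ne C}\theta(C,C')\le2^{-R/2}\quad\text{for each retained }C.
\end{equation}
In particular, they are more than $2R$ apart.

For each required connecting path choose an independent bridge of the route
walk between the appropriate darts. This maps an abstract chain into $G$,
injectively on the edges at each vertex. A \emph{conflict} is a pair of its
vertices that are more than $5R_1$ apart in the abstract chain and at most $2R$
apart in $G$.

By (B1) and (B2) it suffices to estimate conflicts among the cycles and the
free walks leaving them. Those involving two different cycles are bounded by
\eqref{theta}. For a single cycle, $3R_1$-convexity excludes conflicts in which
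both vertices are within $R_1$ steps of it, and there is no conflict between
vertices at most $R_1$ steps apart on one walk. By \eqref{hit}, the remaining
ones have probability $O(T^42^{2R-\beta R_1})$. So the bad events involving any
one bridge have negligible total probability, and the local lemma gives a
choice without conflicts.

Paths of length at most $5R_1$ in the abstract chain map to shortest paths.
The chain is therefore embedded and $2R$-convex. Each connecting path is longer
than $2R$, so convexity persists if some of them are omitted. The vertex set of
a $2R$-convex subgraph is $1$-sparse. Start with the frame formed by the cycles
and their edges in $M$. Add the connecting paths one at a time, putting their
side edges into the matching. Each is an isolated route, so Lemma~\ref{lower}
shows that the result is again a frame.
\end{proof}

\section{Cycles that miss the chain}\label{free}

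It remains to find $M\supseteq N_0$ such that every cycle of $F$ meets $S_0$.
A random $M$ comes close enough to be repaired.

The components of $F-S_0$ are called \emph{threads}. Each is either a path,
joined to $S_0$ by $F$ at both ends, or a \emph{free cycle}. A ball of radius
$3R_1$ is \emph{large}. An \emph{excursion} from a large ball $B$ is a subpath
of a thread that has both ends in $B$ and a nonempty interior outside $B$. A
free cycle $Z$ is \emph{near} $B$ if some thread meets $B$ and passes within
distance $3R_1$ of $Z$. Put $\Lambda=2^{5R}$ and
$k=\lceil(\log n)/R_1\rceil=O(1)$.

\begin{lemma}\label{threads}
There is a perfect matching $M\supseteq N_0$ of $H$ such that every thread has
at most $\Lambda$ vertices, and every large ball has fewer than $k$ excursions
and fewer than $k$ free cycles near it.
\end{lemma}

\begin{proof}
Let $M$ have law $\mu$ conditioned on $N_0\subseteq M$. An \emph{exploration}
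from a vertex $v$ reveals the threads of $2k$ successive starting vertices,
each within distance $3R_1$ of $v$ or of a vertex already explored. Starts that
lie in $S_0$ or have been explored are skipped. From a start we follow its
thread in both directions, and call these two runs \emph{legs}. Each step
reveals the edge of $M$ at one new vertex and adds this vertex to the frame.

A step is a \emph{return} if it is at least the $R_2$-th step of its leg and
the new vertex is within distance $4R_1$ of $v$ or of a vertex explored at
least $R_2$ steps earlier. The exploration \emph{aborts} as soon as a leg has
made $\Lambda/2$ steps or there are $k$ returns pairwise at least $R_2$ steps
apart. It makes at most $2^{R_1}$ steps. Each start can be specified by an
earlier step and a short walk, so there are at most $n2^{10R_1k}$ explorations.

\medskip\noindent Claim 1. \emph{Throughout an exploration the frame is
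$6k$-sparse.}

\medskip\noindent Proof of Claim 1.
Consider the visits of the legs to a ball of radius $R$. Two visits of one leg
begin more than $R_2$ steps apart, by the girth. Apart from the very first
visit and at most one early visit in each of the $4k$ legs, every visit begins
with a return, and these returns are at least $R_2$ steps apart. So there are
at most $5k+1$ visits. The set $S_0$ adds at most one component.

\medskip\noindent Claim 2. \emph{From any stage, the current leg ends within
$O(\log n)$ steps with conditional probability $\Omega(2^{-4R})$.}

\medskip\noindent Proof of Claim 2.
Follow the leg for $R/2$ steps. If it has not ended and its exit is not
$R/2$-clear, then it has followed one of at most $6k$ approaches. By
Lemma~\ref{upper} this has negligible probability. So assume that the exit is
$R/2$-clear of the current set $S$.

At least half of the $p$ ports are farther than $4R_1$ from all explored
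vertices, and these ports are $R/2$-clear as well. Consider the bridge of the
route walk from the exit to the reverse of such a port. Suppose that a dart of
one of its free walks is the first one that is not $(R/10+1)$-clear of $S$.
Then the preceding $R/4$ edges begin an approach, which has negligible
probability.

If a side dart is not $R/10$-clear of the bridge itself, or a vertex is
repeated, then two positions more than $2R_1$ apart along the bridge are within
distance $R/10$. By (B2) and \eqref{hit} with $s=R_1$, this has negligible
probability; note that the first $R_1$ edges of the two free walks are far
apart. Thus the bridge is an isolated route with probability $1-o(1)$.

By Lemma~\ref{mix}(ii), the isolated routes $P$ to this port satisfy
$\sum p(P)=\Omega(1/n)$. Distinct routes give disjoint events. Summing
Lemma~\ref{lower} over routes and ports proves the claim.

\medskip
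By Claim 2, a given exploration aborts because of a long leg with probability
$\exp(-n^{\Omega(1)})$. Now fix a step and condition on the state $R_2$ steps
earlier. At most $2^{6R_1}$ vertices would make the step a return, and each is
reached by at most one path of the required length. By Lemma~\ref{upper} the
step is a return with probability at most $2^{-24R_1}$. Hence $k$ separated
returns occur with probability at most $2^{-23R_1k}$. As
$n2^{-13R_1k}=o(1)$, there is an $M$ for which no exploration aborts.

For this $M$ all threads have at most $\Lambda$ vertices. If a large ball with
centre $v$ had $k$ excursions, we could use one end of each as a start. The
last inner vertex of each excursion would be a return, and the exploration
would abort. If $k$ free cycles were near the ball, we could explore, for each
of them, first the thread witnessing this and then the cycle. The last vertex
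explored on each cycle would be a return, with the same consequence.
\end{proof}

\begin{lemma}\label{repair}
There is a perfect matching $M'\supseteq N_0$ of $H$ such that every cycle of
$G-M'$ meets $S_0$.
\end{lemma}

\begin{proof}
Take $M$ from Lemma~\ref{threads}. For each free cycle $Z$ we find an
alternating cycle $C_Z\subseteq H-S_0$ that uses an edge of $Z$ and meets no
other free cycle, in such a way that no thread contains more than one edge of
all these cycles together.

This suffices. Exchange the edges along all $C_Z$. Every path thread is cut at
most once, so its pieces stay attached to $S_0$. Every free cycle becomes a
path whose ends are joined to such pieces.

For each $Z$ fix a subpath $I_Z$ with $R/2$ edges, and let $B_Z$ be the large
ball around its first vertex. Independently for each $Z$, choose uniformly one
of the $\Omega(R)$ unforced edges of $I_Z$, called the \emph{base}, and let
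$C_Z$ be the random circuit through it. The free walks leave $I_Z$ immediately.
Consequently, within the tree $B_Z$,
\begin{itemize}
\item[($*$)] a subtree disjoint from $I_Z$ can be reached by a free walk only
if the walk starts at the vertex of $I_Z$ nearest to that subtree.
\end{itemize}

The components of the threads inside a large ball are its \emph{segments}. A
segment is \emph{recurrent} if it contains an end of an excursion. A large ball
has fewer than $2k$ recurrent segments, with $O(\log n)$ vertices in total.
They include all segments of free cycles and of threads that have two segments
in the ball. Call an index of a free walk \emph{early} if it is less than
$R_1$, and \emph{late} otherwise.

\medskip\noindent Claim 1. \emph{With probability $1-o(1)$, the circuit $C_Z$
avoids $S_0$, meets free cycles only in its base, and any two of its positions
on a common thread are joined by one of its edges in $F$.}

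\medskip\noindent Proof of Claim 1.
By (B1) and (B2) we may consider the free walks. By ($*$), with probability
$1-O(k/R)$ the base is such that they avoid $S_0$ during their first $R/2$
edges and, after leaving the base, avoid all recurrent segments of $B_Z$ at
early indices. A later first visit to $S_0$ follows an approach for $R/2$
edges, and has negligible probability.

By \eqref{hit}, and since $\Lambda2^{-\beta R_1}\le2^{-2R}$, it is also
negligibly likely that a late vertex $X_i$ of either walk lies
\begin{itemize}
\item on a recurrent segment of the large ball around $X_{i-R_1}$,
\item on a thread met by $X_0,\ldots,X_{i-R_1}$, or
\item on a thread met by the other walk.
\end{itemize}
These exclusions cover all visits to free cycles. They also cover two positions
on one thread, unless both are early, or both lie on one walk fewer than $R_1$
edges apart with the later one late. In these two cases the positions lie in
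$B_Z$ or in the large ball around $X_{i-R_1}$, where $i$ is the later index. If
they are not joined by an edge of the walk in $F$, the path between them uses
$M$. They then lie on different segments of one thread. Both segments are
recurrent, which has been excluded.

\medskip\noindent Claim 2. \emph{For each $Z$, the probabilities that $C_Z$ and
$C_{Z'}$ meet a common path thread add up, over all $Z'\ne Z$, to $o(1)$.}

\medskip\noindent Proof of Claim 2.
By (B1) it suffices to treat one free walk $X$ of $Z$ and one free walk $X'$ of
each $Z'$. Suppose that $X_i$ and $X'_j$ lie on the same path thread.

\smallskip\noindent Case 1. \emph{$j$ is late.}
Fix a vertex $u$. By time reversal, $\sum_{Z'}\Pr(X'_j=u)$ is at most a
constant times the probability that an $M$-walk, started at one of the two
darts of the edge of $M$ at $u$, is on a free cycle at a specified index at
least $R_1$. By \eqref{hit}, applied to recurrent segments, this is
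$O(2^{-\beta R_1}\log n)$. Summing over $j$ and the $O(T\Lambda)$ vertices on
the threads met by $X$ gives a negligible total.

\smallskip\noindent Case 2. \emph{$j$ is early and $i$ is late.}
Condition on all walks $X'$ and on $X_0,\ldots,X_{i-R_1}$. The cycle $Z'$ must
be one of the fewer than $k$ free cycles near the large ball around
$X_{i-R_1}$. The threads met early by their walks have $O(kR_1\Lambda)$
vertices. By \eqref{hit} the total is again negligible.

\smallskip\noindent Case 3. \emph{Both indices are early.}
Now $Z'$ is one of the fewer than $k$ free cycles near $B_Z$. Suppose that
$i\le j$, the other case being symmetric, and condition on $X$. The thread of
$X_i$ has at most $k$ segments in $B_{Z'}$, all disjoint from $I_{Z'}$. An
alternating path meets a segment in at most one edge. To be on a given segment
at an early index $j\ge i$, the walk $X'$ must therefore start at the vertex
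prescribed by ($*$) and follow a prescribed path of at least $i-1$ edges. This
has probability $O(2^{-\beta i}/R)$. Summing over $i$, the segments and $Z'$
gives $O(k^2/R)=o(1)$.

\medskip
By the two claims and the local lemma, the circuits can be chosen
simultaneously as required. The conditions of Claim 1 also ensure that they are
cycles.
\end{proof}

Theorem~\ref{template} follows from Lemmas~\ref{merge}, \ref{embed}
and~\ref{repair}.

\section{Proofs of the main results}\label{appl}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{reduction} gives a spanning subgraph of $G$ that arises from a
$c$-template by subdividing forced edges, with $c$ depending only on
$\varepsilon$. The template has order at least $c2^{g/2}$, so
Theorem~\ref{template} applies once $g$ is large. Its Hamilton cycle contains
all forced edges and therefore extends to a Hamilton cycle of $G$.
\end{proof}

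\begin{proof}[Proof of Corollary~\ref{vt}]
For (i) take $\varepsilon=3-2\sqrt2$. For (ii), Cheeger's inequality bounds the
second eigenvalue away from $3$, which suffices for bipartite graphs. For a
non-bipartite vertex-transitive graph, the least eigenvalue is bounded away
from $-3$ in terms of the expansion, by a theorem of Biswas and Saha \cite{BS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mod}]
The group $\Gamma$ acts regularly on the darts of $\TT$. By Selberg's theorem
(see \cite{Lu}), the quotients of $\TT$ by torsion-free congruence subgroups
are $h$-expanders for an absolute constant $h>0$. The subgroup $\Gamma'$
preserving the bipartition of $\TT$ contains $\Gamma(2)$. If
$\Delta\backslash\TT$ is not bipartite, its double cover is thus the quotient
by the congruence subgroup $\Delta\cap\Gamma'$. Hence
$\lambda(\Delta\backslash\TT)\le3-\varepsilon$ for an absolute $\varepsilon>0$.

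Only finitely many elements of $\Gamma$ move a given vertex by less than $g$.
For large $N$, none of them except the identity lies in $\Gamma(N)$. Since
$\Gamma(N)$ is normal, $\Delta\backslash\TT$ has girth at least $g$, and
Theorem~\ref{main} applies. For normal $\Delta$, the Cayley graph arises from
$\Delta\backslash\TT$ by replacing every vertex with a triangle, and this
preserves hamiltonicity.
\end{proof}

\section{Concluding remarks}

\begin{remark}
{\rm Corollary~\ref{mod} contains infinite families of bounded girth. For fixed
large $N$ and a prime $q$, the group $\Gamma(N)\cap\Gamma_0(q)$ contains the
translation by $N$. Its quotient graph has girth at most $N$, while the order
grows with $q$.}
\end{remark}

\begin{remark}
{\rm The constant $g$ in Theorem~\ref{main} must depend on $\varepsilon$,
because there are connected non-hamiltonian cubic graphs of arbitrarily large
girth. The value given by the proof is very large. Cubic Cayley graphs that
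have small girth but no suitable hexagons remain beyond both the present method
and that of \cite{GM,NSS}.}
\end{remark}

\begin{remark}
{\rm Our spectral assumption excludes graphs that are close to bipartite
without being bipartite. In such graphs an alternating walk rarely passes from
one side to the other, so \eqref{norm} is not available. This leaves the
following question.}
\end{remark}

\begin{problem}
{\rm Is every cubic $h$-expander of sufficiently large girth, in terms of $h$,
hamiltonian?}
\end{problem}

\end{document}
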